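\documentclass[12pt,letterpaper,oneside]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{Complexity Growth of Brownian Circuits\\ under Cliff Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Brownian circuits are a standard continuous-time model of chaotic dynamics on $N$ qubits. The Brown--Susskind conjecture predicts that their complexity grows linearly for an exponentially long time. In this paper, we determine the growth of both their geometric complexity and their gate complexity at a small constant error. We prove that at time $T$ both are $T\exp(\Theta(\sqrt{\ln T\ln N}))$ with high probability, from polynomial times up to $T=4^{N-o(N)}$. Thus, for this model, the conjectured linear lower bound holds in Nielsen's geometry, while the linear upper bound fails by a factor superpolynomial in $N$.
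\end{abstract}

\section{Introduction}

Brown and Susskind \cite{BS} conjectured that the complexity of a chaotic system of $N$ qubits grows linearly in time until it reaches a value exponential in $N$. They framed the conjecture in Nielsen's geometric approach \cite{NDGD}, where the complexity of a unitary operator is its distance from the identity in a right-invariant metric. Rigorous work on the conjecture has mostly concerned random dynamics, with complexity measured by counting gates (see, for example, \cite{BCHKP,CHHLMT,HFKEY,Li,OKHH}). In this paper, we settle the conjecture for Brownian circuits, for both notions of complexity.

Set $D=2^N$. A \emph{generalized Pauli matrix} is a matrix $P=-\sqrt{-1}\,\sigma_{i_1}\otimes\cdots\otimes\sigma_{i_N}$, where $\sigma_0$ is the identity and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. Its \emph{support} is $\{l\mid i_l\neq0\}$, and its \emph{weight} $w(P)$ is the size of the support. Let $\mathcal P_N$ be the set of such matrices of weight at most $2$. For $q>1$, the \emph{cliff metric} is the right-invariant metric on $\mathrm U(D)$ in which the generalized Pauli matrices are orthogonal, with squared length $1$ on $\mathcal P_N$ and $q$ elsewhere. We write $d_q$ for its distance, and $d_\infty$ for the sub-Riemannian distance obtained by allowing only directions in the span of $\mathcal P_N$. With $\Vert A\Vert^2=D^{-1}\mathrm{tr}(A^\dagger A)$, the \emph{geometric complexity} of $U$ with error $\epsilon$ is
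\[
\mathcal L(U,\epsilon):=\inf\{d_\infty(\Id,V)\mid V\in \mathrm U(D),\ \Vert U-V\Vert\leq\epsilon\}.
\]
A \emph{gate} is a unitary operator acting on at most two qubits. The \emph{gate complexity} $G(U,\epsilon)$ is the least number of gates whose product is within $\epsilon$ of $U$ in operator norm. The \emph{Brownian circuit} \cite{LSHOH,Onorati} is the solution of the Stratonovich equation
\begin{equation}\label{eq:brownian}
\mathrm dU_t=\sum_{P\in\mathcal P_N}P\,U_t\circ\mathrm dW_P(t),\qquad U_0=\Id,
\end{equation}
where the $W_P$ are independent standard Brownian motions.

Much is known about gate complexity. For random circuits made of discrete gates, linear growth was proved in \cite{HFKEY} at zero error and in \cite{CHHLMT} at constant error for exponentially long times. Li \cite{Li} recently gave a geometric proof of an almost linear bound up to saturation. For Brownian circuits, Onorati et al.~\cite{Onorati} proved convergence to unitary designs, Oszmaniec et al.~\cite{OKHH} studied saturation and recurrence, and Jian, Bentsen and Swingle \cite{JBS} argued for linear growth by a large-$N$ calculation. Less is known about geometric complexity, because the comparisons with gate complexity in \cite{NDGD,Brown} lose a power. Liu and Zheng \cite[Proposition~3.2]{LZ} showed that, for each fixed $k$, a cliff-metric ball of radius $L$ has metric entropy at most $L^{1+1/k}\mathrm{poly}(N,\ln L)$. This turns a linear entropy bound into a lower bound $T^{1-o(1)}$, which still falls short of linear. To our knowledge, no linear lower bound on the geometric complexity of Brownian circuits at exponential times was known. We will prove the following:

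\begin{theorem}\label{thm:main}
There are absolute constants $A,c,C,\epsilon_0>0$ such that the following statements hold.
\begin{enumerate}
\item[(1)] Let $N$ be sufficiently large, let $N^A\leq T\leq T_N:=4^Ne^{-5\sqrt{N\ln N}}$, and set $\Phi=\sqrt{\ln T\ln N}$. With probability at least $1-e^{-c\Phi}$,
\begin{equation}\label{eq:main}
Te^{c\Phi}\leq\mathcal L(U_T,\epsilon_0)\leq\pi G(U_T,\epsilon_0)\leq Te^{C\Phi}.
\end{equation}
For $T>T_N$, the lower bound and its probability hold with $T_N$ in place of $T$.
\item[(2)] Fix $\lambda>0$ and set $q=2^{\lambda N}$. There is $c_\lambda>0$ such that, for all sufficiently large $N$,
\[
\E\, d_q(\Id,U_T)\geq Te^{c_\lambda\sqrt{N\ln N}}\qquad\text{whenever }0<T\leq\min\{\sqrt q,4^N\}e^{-5\sqrt{N\ln N}}.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} proves that geometric complexity grows at least linearly. By \cite[Theorem~1.1]{LZ}, the diameter of $d_q$ is $\min\{\sqrt q,4^N\}2^{o(N)}$, so the growth in (2) lasts until saturation, up to a subexponential factor. The theorem also shows that the growth is not linear. As soon as $T$ is superpolynomial in $N$, so is $e^{c\Phi}$, and no bound $G(U_T,\epsilon_0)\leq T\,\mathrm{poly}(N)$ can hold. For the same reason, rescaling time in \eqref{eq:brownian} by a power of $N$ does not affect these conclusions.

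The extra factor comes from the roughness of white noise, which is essential to our proof. We do not obtain a linear lower bound on the geometric complexity of discrete random circuits. Nor do we address time-independent Hamiltonians, for which see \cite{LPC}.

The starting point is the idea of Liu and Zheng \cite{LZ}: cut a horizontal path into short arcs, record finitely many quantized Dyson coefficients on each, and compare the resulting covering number with the spread of a random unitary operator. They take that operator to be Haar distributed. We apply their idea at many scales at once, and finish with a random rounding step taken from Campbell's compiler \cite{Campbell}. We then show that $U_T$ has more entropy than a ball of radius $T$ can hold. This second step uses the entropy inequalities of Kaimanovich and Vershik \cite{KV}, the relation between information and estimation error \cite{GSV}, and a finite-difference commutator argument in the spirit of H\"ormander \cite{Hormander}.

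The paper has four further sections. Section~2 fixes notation and proves the upper bound in \eqref{eq:main}. Section~3 contains the covering estimate for balls, and Section~4 the entropy estimate for Brownian circuits. In Section~5, we compare the two and prove Theorem~\ref{thm:main}.

\section{Preliminaries}

Throughout, $N$ is sufficiently large, and $c,C$ denote positive absolute constants that may change from line to line.

\subsection{Matrix norms and cliff metrics}

We regard $M_D(\mathbb C)$ as a real Euclidean space of dimension $2\cdot4^N$, with inner product $\langle A,B\rangle=D^{-1}\mathrm{Re}\,\mathrm{tr}(A^\dagger B)$. The generalized Pauli matrices form an orthonormal basis of $\mathfrak u(D)$, and $\Vert A\Vert\leq\Vert A\Vert_\op\leq2^{N/2}\Vert A\Vert$. For skew-Hermitian $A,B$, and in either norm,
\begin{equation}\label{eq:exp}
\begin{gathered}
\Vert e^A-e^B\Vert\leq\Vert A-B\Vert,\qquad\Vert e^A-\Id-A\Vert\leq\tfrac12\Vert A\Vert_\op^2,\\
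\Vert e^{A+B}-e^Be^A\Vert\leq\tfrac12\Vert[A,B]\Vert .
\end{gathered}
\end{equation}
We write $\dist$ for distance in the norm $\Vert\cdot\Vert$, and $\Pi_{\mathcal V}$ for the orthogonal projection onto a subspace $\mathcal V$. Set $b_N=|\mathcal P_N|\leq5N^2$.

Every gate is at $d_\infty$-distance at most $\pi$ from $\Id$ \cite[Lemma~2.6]{LZ}. Moreover, if $d_q(\Id,U)<L$, then deleting the non-horizontal part of the velocity of a short path gives $V$ with $d_\infty(\Id,V)<L$ and $\Vert U-V\Vert<L/\sqrt q$ \cite[proof of Lemma~3.1]{LZ}. Hence
\begin{equation}\label{eq:compare}
\mathcal L(U,\epsilon)\leq\pi G(U,\epsilon),\qquad d_q(\Id,U)\geq\min\{\mathcal L(U,\epsilon),\epsilon\sqrt q\}.
\end{equation}

Let $\psi$ be a unitary representation of $\mathrm U(D)$. For a smooth vector $v$, set $\mathcal E(v)=\sum_{P\in\mathcal P_N}\Vert\mathrm d\psi(P)v\Vert^2$. Differentiating $\psi(\gamma(t))^{-1}v$ along a horizontal path $\gamma$ and using the Cauchy--Schwarz inequality gives
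\begin{equation}\label{eq:rep}
\Vert\psi(U)v-v\Vert\leq d_\infty(\Id,U)\,\mathcal E(v)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:pauli}
Let $P$ have weight $j\geq2$, and let $x\in\mathbb R$. Then $e^{xP}$ is a product of at most $2j$ gates, and $d_\infty(\Id,e^{xP})\leq5^j|x|^{1/j}$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=2$, $e^{xP}$ is a gate, at distance at most $\min\{|x|,\pi\}$. Let $j\geq3$. Choose a generalized Pauli matrix $A$ of weight $2$, supported inside the support of $P$, which agrees with $P$ on exactly one of its two qubits. Then $A$ anticommutes with $P$, and $B=PA$ is, up to sign, a generalized Pauli matrix of weight $j-1$. The matrices $A,B,P$ multiply as the quaternion units. In particular $e^{xP}=e^{\pi A/4}e^{xB}e^{-\pi A/4}$, which gives the gate count. It also gives the distance bound for $|x|\geq4^{-j}$, since $2\pi j\leq5^j/4$.

By symmetry it remains to treat $0<x<4^{-j}$. Set $\beta=x^{1-1/j}$, so that $x\leq\beta\leq1/16$. We have
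\[
e^{\beta B}e^{xP}e^{\beta B}=\cos x\cos2\beta\ \Id+\cos x\sin2\beta\ B+\sin x\ P=e^{\alpha A}e^{\phi B}e^{-\alpha A},
\]
where $\cos\phi=\cos x\cos2\beta$ and $\tan2\alpha=\tan x/\sin2\beta$. Here $0<\phi\leq3\beta$ and $0<\alpha\leq x/\beta$. Therefore
\[
d_\infty(\Id,e^{xP})\leq2x^{1/j}+5^{j-1}(2+\sqrt3)x^{1/j}\leq5^jx^{1/j}.\qedhere
\]
\end{proof}

\subsection{Brownian circuits and scrambling}

The process $U_t$ has independent stationary increments, and $U_t^\dagger$ has the same law as $U_t$. The next lemma is a weak form of the known convergence to a unitary $2$-design \cite{Onorati}. We include a short proof.

\begin{lemma}\label{lem:scramble}
Let $g$ have the law of $U_{N^6}$. For all $A,B\in M_D(\mathbb C)$ and every subspace $\mathcal V\subseteq\mathfrak{su}(D)$ of dimension $d$,
\[
\E\Vert\Pi_{\mathcal V}(gAg^\dagger)\Vert^2\leq3d\,4^{-N}\Vert A\Vert^2,\qquad\E\Vert BgAg^\dagger\Vert^2\leq2\Vert A\Vert^2\Vert B\Vert^2 .
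\]
\end{lemma}

\begin{proof}
Let $\psi=\Ad\otimes\Ad$. The Clifford group is a unitary $2$-design \cite{DCEL}, and each of its elements is a product of $O(N^2)$ gates \cite{AG}. If $v$ is orthogonal to the invariant vectors, the average of $\psi(U)v$ over the Clifford group is therefore zero, and \eqref{eq:rep} gives $\Vert v\Vert^2\leq CN^4\mathcal E(v)$. Since $\E\psi(U_t)=\exp(\frac t2\sum_{P\in\mathcal P_N}\mathrm d\psi(P)^2)$, the operator $\E\psi(g)$ is within $e^{-cN^2}\leq4^{-3N}$ of the Haar average. The same follows for $\Ad$.

For Haar distributed $g$, the first expectation is at most $d\Vert A\Vert^2/(4^N-1)$, and the second equals $\Vert A\Vert^2\Vert B\Vert^2$. The errors are at most $4^{-3N}d\Vert A\Vert^2$ and $4^{-3N}\Vert AA^\dagger\Vert\Vert B^\dagger B\Vert\leq4^{-3N}2^N\Vert A\Vert^2\Vert B\Vert^2$, respectively.
\end{proof}

\subsection{Dyson expansion and the upper bound}

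Since $P^2=-\Id$, the It\^o form of \eqref{eq:brownian} has drift $-\frac12b_NU_t$. Iterating it gives the Dyson expansion
\begin{equation}\label{eq:dyson}
U_t=e^{-b_Nt/2}\sum_{n\geq0}\ \sum_{\boldsymbol\alpha=(P_1,\ldots,P_n)\in\mathcal P_N^n}a_{\boldsymbol\alpha}(t)\,P_1\cdots P_n,
\end{equation}
where $a_{\boldsymbol\alpha}(t)$ is an $n$-fold iterated It\^o integral with $\E a_{\boldsymbol\alpha}(t)^2=t^n/n!$. We will use hypercontractivity \cite[Chapter~5]{Janson}: every $y$ in the $n$-th Wiener chaos satisfies
\begin{equation}\label{eq:hyper}
\Vert y\Vert_{L^p}\leq(p-1)^{n/2}\Vert y\Vert_{L^2},\qquad p\geq2.
\end{equation}

\begin{lemma}\label{lem:upper}
Let $N\leq T\leq4^N$. With probability at least $1-2^{3N-N^2}$,
\[
G(U_T,4N^{-3})\leq Te^{C\sqrt{\ln T\ln N}}.
\]
\end{lemma}

\begin{proof}
Set $m=\lceil\sqrt{\ln T/\ln N}\rceil+5$, $\rho=N^m$ and $S=\lceil TN^{4m+8}\rceil\leq2^{3N}$. Divide $[0,T]$ into $S$ intervals of length $h$. The norm $[\sum a_PP]_\rho:=\sum|a_P|\rho^{w(P)}$ on $M_D(\mathbb C)$ is submultiplicative. By \eqref{eq:dyson} and \eqref{eq:hyper} with $p=N^2$, the $L^p$-norm of $[U_h-\Id]_\rho$ is at most
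\[
\tfrac12b_Nh+\sum_{n\geq1}(b_N\rho^2N\sqrt h)^n\leq\tfrac14 .
\]
Thus, with the stated probability, each of the $S$ increments $g$ satisfies $[g-\Id]_\rho\leq\frac12$.

The logarithmic series then gives $g=e^\Omega$ with $\Omega$ skew-Hermitian and $[\Omega]_\rho\leq1$. Deleting the terms of weight greater than $m$ changes $g$ by at most $\rho^{-m}$ in operator norm. Apart from a phase, there remain at most $(3N+1)^m$ terms, whose coefficients have $\ell^1$-norm at most $1/\rho$.

Suzuki's formula of order $2m$ \cite{Suzuki} uses each term $2\cdot5^{m-1}$ times, with multipliers of modulus at most $1$, and agrees with the exponential of the sum through order $2m$. By Taylor's theorem, its error is at most $2(5^m/\rho)^{2m+1}\leq\rho^{-m}$. The total error is at most $2SN^{-m^2}\leq4N^{-3}$. By Lemma~\ref{lem:pauli}, the number of gates is at most $TN^{Cm}$.
\end{proof}

\section{Covering estimates for infinite-cliff balls}

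In this section, we bound the covering numbers of $B_\infty(L):=\{U\mid d_\infty(\Id,U)<L\}$. We subdivide a path into a tree of arcs. On an arc of level $j$ we record only the part of weight at most $j+1$ of the error left by its sub-arcs. Short arcs are numerous but need few coefficients, and long arcs need many coefficients but are few.

For $\rho\geq1$ and $A=\sum a_PP\in\mathfrak{su}(D)$, set
\[
|A|_\rho:=\sum|a_P|\rho^{w(P)-1}\geq\Vert A\Vert_\op .
\]
A nonzero commutator $[P,P']$ is $\pm2$ times a generalized Pauli matrix of weight at most $w(P)+w(P')-1$. Hence $|[A,B]|_\rho\leq2|A|_\rho|B|_\rho$.

\begin{lemma}\label{lem:magnus}
Let $\dot u=X(t)u$ and $u(0)=\Id$, with $X(t)\in\mathfrak{su}(D)$, and set $\ell=\int_0^1|X(t)|_\rho\dd t$.
\begin{enumerate}
\item[(1)] $|\Ad(u(1)^{\pm1})A|_\rho\leq e^{2\ell}|A|_\rho$.
\item[(2)] If $\ell\leq1/8$, then $u(1)=e^\Omega$ with $|\Omega|_\rho\leq2\ell$.
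\item[(3)] If $|A|_\rho,|\Omega|_\rho\leq1/64$, then $e^{-A}e^\Omega=e^E$ with $|E|_\rho\leq4|\Omega-A|_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(1) follows from the Dyson expansion of $\Ad(u^{\pm1})$. For~(2), we use the Magnus equation $\dot\Omega=\sum_{n\geq0}\frac{B_n}{n!}\ad_\Omega^nX$ \cite{BCOR}, in which the Bernoulli numbers satisfy $|B_n|\leq n!$. It gives $|\dot\Omega|_\rho\leq2|X|_\rho$ as long as $|\Omega|_\rho\leq1/4$. For~(3), set $\Omega_s=A+s(\Omega-A)$ and $u(s)=e^{-A}e^{\Omega_s}$. Then
\[
\dot uu^{-1}=\Ad(e^{-A})\int_0^1\Ad(e^{t\Omega_s})(\Omega-A)\dd t .
\]
By~(1), this has norm at most $2|\Omega-A|_\rho\leq1/16$, and (2) applies.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $2\leq k\leq2\sqrt N$ be an integer and set $\Lambda=\lceil9N/k\rceil$. Suppose that $1\leq L\leq4^N$ and $N^3L\leq\Lambda^{k(k-1)}$. Then there is a finite set $\mathcal C\subseteq\mathrm U(D)$ with
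\[
\ln|\mathcal C|\leq N^5e^k\Lambda^kL
\]
such that $\dist(U,\mathcal C)\leq N^{-1/3}$ for every $U\in B_\infty(L)$.
\end{proposition}

\begin{proof}
Up to a phase, $U$ is the endpoint of a horizontal path in $\mathrm{SU}(D)$ whose velocity satisfies $\int|X|_1\dd t\leq\sqrt{b_N}L$. Set $\kappa=2^{-9}$ and $S=\lceil\sqrt{b_N}L\Lambda/\kappa\rceil\leq CN^2L$. Divide the path into $S$ arcs of equal $|\cdot|_1$-length, called arcs of level $k$. For $j=k,\ldots,1$, divide each arc of level $j$ into $\Lambda$ equal arcs of level $j-1$. Set $\rho_j=\Lambda^{k+1-j}$. An arc of level $j$ has $|\cdot|_1$-length at most $\kappa/\rho_j$, and hence $|\cdot|_{\rho_j}$-length at most $\kappa$.

Let $u_v$ be the propagator of an arc $v$. By induction on its level $j$, we construct $\hat u_v$ and $E_v$ with
\begin{equation}\label{eq:induction}
u_v=\hat u_ve^{E_v},\qquad|E_v|_{\rho_{j+1}}\leq\varepsilon_j:=2\kappa\Lambda^{-1-j(j-1)/2}.
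\end{equation}
For $j=0$, take $\hat u_v=\Id$ and use Lemma~\ref{lem:magnus}(2). For $j\geq1$, label the sub-arcs of $v$ by $1,\ldots,\Lambda$ in order, and set $z_i=u_i\cdots u_1$ and $z_0=\Id$. Then
\[
\hat u_\Lambda\cdots\hat u_1=u_v\,e^{-\Ad(z_{\Lambda-1}^{-1})E_\Lambda}\cdots e^{-\Ad(z_0^{-1})E_1}=u_ve^{-\Omega},
\]
where $|\Omega|_{\rho_j}\leq4\Lambda\varepsilon_{j-1}\leq1/64$ by Lemma~\ref{lem:magnus}(1) and~(2). Let $A_v$ be the part of $\Omega$ of weight at most $j+1$, and set $\hat u_v=\hat u_\Lambda\cdots\hat u_1e^{A_v}$. Then $u_v=\hat u_ve^{-A_v}e^\Omega$, and Lemma~\ref{lem:magnus}(3) gives $E_v$ with
\[
|E_v|_{\rho_{j+1}}\leq4|\Omega-A_v|_{\rho_{j+1}}\leq4\Lambda^{-j-1}|\Omega|_{\rho_j}\leq16\Lambda^{-j}\varepsilon_{j-1}\leq\varepsilon_j .
\]
This proves \eqref{eq:induction}.

We next remove the errors at level $k$. For each arc $v$ of this level, write $E_v=\sum e_PP$, so that $\sum|e_P|\leq\varepsilon_k$. Independently for each $v$, let $F_v$ equal $\mathrm{sgn}(e_P)\varepsilon_kP$ with probability $|e_P|/\varepsilon_k$, and $0$ with the remaining probability. Then $\E F_v=E_v$, so $\Vert\E e^{F_v}-e^{E_v}\Vert_\op\leq\varepsilon_k^2$ by \eqref{eq:exp}. Let $\hat U$ be the time-ordered product of the factors $\hat u_ve^{F_v}$, multiplied by the phase. By independence and telescoping,
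\[
\E\Vert\hat U-U\Vert^2=2\langle U,U-\E\hat U\rangle\leq2S\varepsilon_k^2\leq C/N .
\]
Fix an outcome with $\Vert\hat U-U\Vert^2\leq C/N$.

It remains to count. For $1\leq m\leq k+1$, the number of generalized Pauli matrices of weight at most $m$ is at most $(3eN/m)^m\leq e^k\Lambda^m$. Thus the matrices $A_v$ have at most
\[
S\sum_{j=1}^k\Lambda^{k-j}e^k\Lambda^{j+1}=Ske^k\Lambda^{k+1}\leq2^{3N}
\]
coefficients in total, all in $[-1,1]$. Rounding these coefficients and the phase angle to multiples of $2^{-4N}$ changes $\hat U$ by at most $2^{1-N}$. Each rounded number, and each $F_v$, takes at most $e^{CN}$ values. Let $\mathcal C$ consist of all the resulting products. Since $k\Lambda\leq10N$, we have $\ln|\mathcal C|\leq CN^4e^k\Lambda^kL$.
\end{proof}

\section{Entropy estimates for Brownian circuits}

In this section, we observe $U_t$ through Gaussian noise and bound from below the information carried by the observation. The argument is by contradiction. If the information grows slowly, small rotations by Pauli matrices of fairly large weight cannot be detected (Lemma~\ref{lem:single}). The last stretch of the Brownian path spreads these rotations over a much larger subspace (Lemma~\ref{lem:rank}). On the other hand, rotations in any sufficiently large subspace can be detected (Lemma~\ref{lem:detect}).

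\subsection{The Gaussian channel}

We write $I(\cdot\,;\cdot)$ for mutual information and $\Ent$ for differential entropy, and use their standard properties \cite{CT}. The letters $Z,Z'$ denote standard Gaussian vectors in $M_D(\mathbb C)$, independent of each other and of everything else. Their law is invariant under left and right multiplication by unitary matrices. For a random matrix $A$,
\begin{equation}\label{eq:capacity}
I(A;A+\delta Z)=\Ent(A+\delta Z)-\Ent(\delta Z)\leq\frac{\E\Vert A\Vert^2}{2\delta^2}.
\end{equation}
For $\delta>0$, and for a random $\xi\in\mathfrak u(D)$ independent of $U_t$, define
\[
H_\delta(t):=I(U_t;U_t+\delta Z),\qquad\Delta_{\delta,t}(\xi):=I(\xi;e^\xi U_t+\delta Z).
\]
By data processing, $H_\delta(t)$ is nonincreasing in $\delta$. If $\mathcal C$ is a finite set, conditioning on the point of $\mathcal C$ nearest to $U_t$ and using \eqref{eq:capacity} gives
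\begin{equation}\label{eq:code}
H_\delta(t)\leq\ln|\mathcal C|+\frac{\E\,\dist(U_t,\mathcal C)^2}{2\delta^2}.
\end{equation}

\begin{lemma}\label{lem:concave}
The function $t\mapsto H_\delta(t)$ is nondecreasing and concave, and $H_\delta(0)=0$. For every $V\in\mathrm U(D)$, the total variation distance between the laws of $VU_T+\delta Z$ and $U_T+\delta Z$ is at most $d_\infty(\Id,V)(H_\delta(T)/T)^{1/2}$.
\end{lemma}

\begin{proof}
Let $g$ be an independent copy of $U_s$. By the invariance of $Z$,
\begin{equation}\label{eq:increment}
H_\delta(t+s)-H_\delta(t)=I(g;gU_t+\delta Z)\geq0.
\end{equation}
Multiplying the observation on the right by a further independent increment increases $t$ and cannot increase the information. Hence the increments \eqref{eq:increment} are nonincreasing in $t$, and the continuous function $H_\delta$ is concave.

Let $p_t$ be the density of $U_t+\delta Z$, and let $X_P$ be differentiation along the divergence-free vector field $y\mapsto Py$. Then $\partial_tp_t=\frac12\sum_{P\in\mathcal P_N}X_P^2p_t$. The density $p_t$ is a mixture of Gaussians with bounded centers, so we may integrate by parts to obtain
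\[
H_\delta'(t)=\frac12\sum_{P\in\mathcal P_N}\int\frac{(X_Pp_t)^2}{p_t}=2\,\mathcal E(\sqrt{p_t}),
\]
where $\mathcal E$ refers to the representation on $L^2(M_D(\mathbb C))$ given by left multiplication. Concavity gives $H'_\delta(T)\leq H_\delta(T)/T$. The total variation distance of two densities is at most the $L^2$-distance of their square roots, so \eqref{eq:rep} completes the proof.
\end{proof}

Small changes in a perturbation can be absorbed by increasing the noise. Let $\theta$ be a random variable independent of $U_t$, and let $F,F'$ be matrix-valued functions of $\theta$. Then
\begin{equation}\label{eq:stable}
I(\theta;F'U_t+\sqrt2\,\delta Z)\leq I(\theta;FU_t+\delta Z)+\frac{\E\Vert F-F'\Vert^2}{2\delta^2}.
\end{equation}
Indeed, set $Y=FU_t+\delta Z$ and $Y'=Y+(F'-F)U_t+\delta Z'$. The left side equals $I(\theta;Y')\leq I(\theta;Y)+I(\theta;Y'\mid Y)$. The last term is at most $\Ent(Y'-Y)-\Ent(\delta Z')$, to which \eqref{eq:capacity} applies.

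\begin{lemma}\label{lem:rules}
Let $\xi,\xi_1,\ldots,\xi_m$ be independent random elements of $\mathfrak u(D)$, and set $\Xi=\xi_1+\cdots+\xi_m$.
\begin{enumerate}
\item[(1)] Let $0\leq s\leq t$, let $g$ have the law of $U_s$, and let $\E_g$ denote the average over its value. Then
\[
\E_g\,\Delta_{\delta,t-s}(g^\dagger\xi g)\leq\Delta_{\delta,t}(\xi)+H_\delta(t)-H_\delta(t-s).
\]
\item[(2)] $\displaystyle\Delta_{\sqrt2\delta,t}(\Xi)\leq\sum_{i=1}^m\Delta_{\delta,t}(\xi_i)+\frac1{8\delta^2}\sum_{i=1}^m\E\Vert[\xi_i,\Xi]\Vert^2$.
\item[(3)] $\displaystyle\Delta_{\sqrt2\delta,t}(\xi_1)\leq\Delta_{\delta,t}(\xi_1+\xi_2)+\frac1{8\delta^2}\E\Vert[\xi_1,\xi_2]\Vert^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(1), set $Y=e^\xi gU_{t-s}+\delta Z$. The chain rule gives
\[
I(\xi;Y\mid g)\leq I(\xi,g;Y)=I(\xi;Y)+I(g;Y\mid\xi).
\]
Multiplying $Y$ by $g^\dagger$ identifies the left side. Multiplying it by $e^{-\xi}$ identifies the last term with an increment \eqref{eq:increment}.

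For~(2), set $Y=e^\Xi U_t+\sqrt2\delta Z$. By independence, $I(\Xi;Y)\leq\sum_iI(\xi_i;Y\mid(\xi_l)_{l\neq i})$. In the $i$-th term, multiply $Y$ by the known matrix $e^{\xi_i-\Xi}$. Then apply \eqref{eq:stable} with $F=e^{\xi_i}$ and $F'=e^{\xi_i-\Xi}e^\Xi$, and use \eqref{eq:exp}.

For~(3), set $Y=e^{\xi_1+\xi_2}U_t+\delta Z$. Then $I(\xi_1+\xi_2;Y)=I(\xi_1,\xi_2;Y)\geq I(\xi_1;Y\mid\xi_2)$. Apply \eqref{eq:stable} with $F=e^{-\xi_2}e^{\xi_1+\xi_2}$ and $F'=e^{\xi_1}$.
\end{proof}

\subsection{Undetectable and detectable perturbations}

\begin{lemma}\label{lem:single}
Let $P$ have weight $j\geq2$, let $x$ be a centered Gaussian with variance $a^2$, and let $2^{-N}\leq\delta\leq1$. Set $\varrho=5^ja^{1/j}(H_\delta(T)/T)^{1/2}$. Then
\[
\Delta_{\sqrt2\delta,T}(xP)\leq CN\sqrt\varrho+\delta^2 .
\]
\end{lemma}

\begin{proof}
Reduce $x$ modulo $2\pi$ to $[-\pi,\pi]$ and round toward zero to a multiple $\bar x$ of $\delta^2$. Then $|\bar x|\leq|x|$, and $\bar x$ takes at most $e^{CN}$ values. By \eqref{eq:stable}, it suffices to show that $I(\bar x;Y)\leq CN\sqrt\varrho$ for $Y=e^{\bar xP}U_T+\delta Z$.

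By Lemmas~\ref{lem:pauli} and~\ref{lem:concave}, we can couple $Y$ with a variable $Y'$ independent of $\bar x$ so that $\PP(Y\neq Y')\leq\varrho$. Let $J$ be the indicator of $Y\neq Y'$. The Shannon entropy of $J$ is at most $2\sqrt\varrho$, and hence
\[
I(\bar x;Y)\leq I(\bar x;J\mid Y')+I(\bar x;Y\mid Y',J)\leq2\sqrt\varrho+CN\min\{\varrho,1\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:detect}
Let $\sigma\geq2^{-N}$ and $t\geq N^6$, and suppose that $\sigma^2H_\sigma(t)\leq40^{-4}/16$. Let $\mathcal V\subseteq\mathfrak{su}(D)$ be a subspace of dimension $d$. Let $\zeta$ be a centered Gaussian with covariance $b^2\Pi_{\mathcal V}$, where $b=40\sigma$, and suppose that $\E\Vert\zeta\Vert_\op^4\leq\sigma^2$. Then
\[
d\leq\Delta_{\sigma,t}(\zeta)+H_\sigma(t)-H_\sigma(t-N^6).
\]
\end{lemma}

\begin{proof}
We may assume $d\geq1$. Set $s=t-N^6$, let $g$ be an independent copy of $U_{N^6}$, and define
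\[
Y=g^\dagger e^\zeta g\,U_s+\sigma Z,\qquad\Theta=U_s+\sigma Z+bZ'.
\]
By Lemma~\ref{lem:rules}(1), it suffices to prove $I(\zeta;Y\mid g)\geq d$. We regard $\Theta$ as side information. By \eqref{eq:capacity} and \eqref{eq:exp}, its cost is
\begin{equation}\label{eq:side}
I(\zeta;\Theta\mid Y,g)\leq\Ent(\Theta-Y)-\Ent(bZ')\leq\frac{\E\Vert\zeta\Vert^2}{2b^2}=\frac d2 .
\end{equation}

In a Gaussian channel, the derivative of the mutual information with respect to the inverse noise variance is half the minimum mean-square error \cite{GSV}, and this error is nonincreasing in the inverse variance. Consequently
\[
\E\Vert U_s-\E[U_s\mid\Theta]\Vert^2\leq2(\sigma^2+b^2)H_\sigma(s)\leq4b^2H_\sigma(t).
\]
Let $V$ be a unitary matrix nearest to $\E[U_s\mid\Theta]$, and set $B=U_sV^\dagger-\Id$. Then
\[
\E\Vert B\Vert^2\leq16b^2H_\sigma(t)\leq40^{-2}.
\]

We estimate $\zeta$ by $\hat\zeta=\Pi_{\mathcal V}(gYV^\dagger g^\dagger)$. Since $\Pi_{\mathcal V}\Id=0$,
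\[
\hat\zeta-\zeta=\Pi_{\mathcal V}\Bigl((e^\zeta-\Id-\zeta)+gBg^\dagger+(e^\zeta-\Id)gBg^\dagger+\sigma gZV^\dagger g^\dagger\Bigr).
\]
The matrices $B$ and $ZV^\dagger$ are independent of $(g,\zeta)$. We also have $\E\Vert ZV^\dagger\Vert^2=2\cdot4^N$, and $\Vert(e^\zeta-\Id)A\Vert\leq\Vert\zeta A\Vert$ for every $A$. By \eqref{eq:exp} and Lemma~\ref{lem:scramble}, the four projected terms have mean squares at most
\[
\sigma^2/4,\qquad3d\,4^{-N}\leq3d\sigma^2,\qquad2db^2\,40^{-2}=2d\sigma^2,\qquad6d\sigma^2,
\]
respectively. Hence $\E\Vert\hat\zeta-\zeta\Vert^2\leq49d\sigma^2$. Since $\zeta$ is independent of $g$, and Gaussians maximize entropy for a given second moment,
\[
I(\zeta;Y,\Theta\mid g)\geq I(\zeta;\hat\zeta)\geq\frac d2\ln\frac{b^2}{49\sigma^2}\geq\frac{3d}2 .
\]
Subtracting \eqref{eq:side} completes the proof.
\end{proof}

\subsection{Spreading a subspace}

Split the qubits into sets $K_1$ and $K_2$, with $|K_1|=\lfloor N/2\rfloor$. For a set $Q$ of qubits, let $P_Q$ be the generalized Pauli matrix with factor $\sigma_3$ on $Q$ and $\sigma_0$ elsewhere. These matrices commute. Given integers $2\leq j,r\leq\sqrt N$ with $r$ even, define
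\begin{equation}\label{eq:family}
\mathcal B=\{Q\subseteq K_1\mid|Q|=j\},\qquad n=|\mathcal B|,\qquad f=\binom{|K_2|}r,\qquad h=N^{-6r}.
\end{equation}

\begin{lemma}\label{lem:rank}
Let $g_1,\ldots,g_f$ be independent copies of $U_h$, and let $\Gamma$ be the operator on $\mathfrak{su}(D)$ given by
\[
\Gamma A=\sum_{i=1}^f\sum_{Q\in\mathcal B}\langle g_i^\dagger P_Qg_i,A\rangle\,g_i^\dagger P_Qg_i .
\]
The number $d$ of eigenvalues of $\Gamma$ that are at least $h^r/4$ satisfies $\E d\geq9^{-r}nf/16$.
\end{lemma}

\begin{proof}
Since $U_h^\dagger$ and $U_h$ have the same law, we study $V_t=\Ad(U_t)P_Q$. The operator $M=\frac12\sum_{P\in\mathcal P_N}\ad_P^2$ is diagonal in the Pauli basis, with eigenvalues in $[-2b_N,0]$, and
\[
V_t=e^{tM}P_Q+\sum_{P\in\mathcal P_N}\int_0^te^{(t-s)M}\ad_PV_s\dd W_P(s).
\]
Iterate this identity to obtain the Dyson expansion of $V_h$ through order $r$. Since $\Vert\ad_PA\Vert\leq2\Vert A\Vert$ and $\Vert V_s\Vert=1$, the It\^o isometry bounds the mean square of the remainder by $(4b_Nh)^{r+1}$.

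Consider the coefficient of $P_{Q'\cup F}$, where $Q'\in\mathcal B$, $F\subseteq K_2$ and $|F|=r$. Each $\ad_P$ adds at most one qubit to the support, and if it adds one, it removes none. Thus terms of order less than $r$ do not contribute, and terms of order $r$ contribute only if $Q'=Q$. Call this contribution $y_F$. It lies in the $r$-th Wiener chaos and involves only words in $\mathcal P_N^r$ whose letters touch exactly the qubits $F$ in $K_2$. Hence the $f$ variables $y_F$ are orthogonal. By symmetry they have a common variance $v$.

To bound $v$ from below, fix $l_0\in Q$. For $l\in F$, take the letter with $\sigma_1$ on $l_0$ and $\sigma_3$ on $l$. Since $r$ is even, each of the $r!$ orderings of these letters sends $P_Q$ to $\pm2^rP_{Q\cup F}$. Each ordering contributes at least $4^re^{-4b_Nh}h^r/r!$ to the variance, so $v\geq h^r$.

Let $\mathcal Y$ be the $nf\times nf$ matrix with entries $\langle P_{Q'\cup F},g_i^\dagger P_Qg_i\rangle$, with rows $(Q',F)$ and columns $(Q,i)$. Then $\mathcal Y\mathcal Y^{\mathsf T}$ is a compression of $\Gamma$. We have shown that $\mathcal Y=\mathcal Y_0+\mathcal R$, where $\mathcal Y_0$ is block diagonal with $n$ blocks, and the unnormalized Frobenius norm of $\mathcal R$ satisfies
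\[
\E\Vert\mathcal R\Vert_F^2\leq nf(4b_Nh)^{r+1}.
\]

A block $\mathcal X$ of $\mathcal Y_0$ has $f$ independent columns distributed as $y=(y_F)_F$. By \eqref{eq:hyper} and Minkowski's inequality, $\E|y|^4\leq9^r(fv)^2$. A uniformly chosen eigenvalue $\mu$ of $\mathcal X\mathcal X^{\mathsf T}$ therefore satisfies
\[
\E\mu=fv,\qquad\E\mu^2=\E|y|^4+f(f-1)v^2\leq2\cdot9^r(fv)^2 .
\]
The Paley--Zygmund inequality gives $\PP(\mu\geq fv/2)\geq9^{-r}/8$. Thus, on average, $\mathcal Y_0$ has at least $9^{-r}nf/8$ singular values that are at least $h^{r/2}$.

By Mirsky's inequality \cite{Mirsky}, the ordered singular values of $\mathcal Y$ and $\mathcal Y_0$ differ by at most $\Vert\mathcal R\Vert_F$ in $\ell^2$. The expected number of them that differ by more than $h^{r/2}/2$ is at most
\[
4nf(4b_N)^{r+1}h\leq4nf(400/N^2)^r\leq9^{-r}nf/16 .
\]
Subtracting this from the previous count proves the lemma.
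\end{proof}

\subsection{The information rate}

From now on, fix
\[
\eta=\frac1{200},\qquad\epsilon_1=\frac{40^{-4}}{256}.
\]

\begin{proposition}\label{prop:entropy}
There is an absolute constant $k_0$ with the following property. Let $k$ be an integer with $k_0\leq k\leq\sqrt N$, and set $\omega=\ln(N/k)$ and $R=e^{(1+\eta/4)k\omega}$. Suppose that $T\geq e^{(k-2)^2\omega}$ and $TR\leq4^N$, and set $\delta=(TR)^{-1/2}$. Then
\[
H_\delta(T)>\epsilon_1TR .
\]
\end{proposition}

\begin{proof}
Note that $\frac12\ln N\leq\omega\leq\ln N$. Terms of order $k+\omega$ are therefore smaller than any prescribed multiple of $k\omega$ once $k_0$ and $N$ are large, and we use this repeatedly.

Suppose that $H_\delta(T)\leq\epsilon_1TR$. By Lemma~\ref{lem:concave},
\begin{equation}\label{eq:rate}
H_\sigma(t)-H_\sigma(t-s)\leq sR\qquad\text{for }\sigma\geq\delta\text{ and }T/2\leq t-s\leq t\leq T.
\end{equation}
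Set $r=2\lceil\eta k/2\rceil$ and $j=k-r/2$, and use the notation \eqref{eq:family}. Define
\[
a=320\,\delta h^{-r/2}=320\,\delta N^{3r^2},\qquad\vartheta=e^{-\eta k\omega/30}.
\]
Then
\begin{equation}\label{eq:amplitude}
\ln(1/a)\geq\tfrac12(k-2)^2\omega-6r^2\omega-\ln320\geq(\tfrac12-7\eta^2)k^2\omega .
\end{equation}
Since $j\leq(1-\eta/2)k$, it follows that
\[
\tfrac1j\ln(1/a)-\tfrac12\ln R\geq\Bigl((\tfrac12-7\eta^2)(1+\tfrac\eta2)-\tfrac12-\tfrac\eta8\Bigr)k\omega\geq\frac{\eta k\omega}{12}.
\]

Let $x_Q$, for $Q\in\mathcal B$, be independent centered Gaussians with variance $a^2$, and set $\xi=\sum_Qx_QP_Q$. In Lemma~\ref{lem:single} we have $\varrho\leq5^ke^{-\eta k\omega/12}$, so $\Delta_{\sqrt2\delta,T}(x_QP_Q)\leq\vartheta$. The matrices $P_Q$ commute, and Lemma~\ref{lem:rules}(2) gives $\Delta_{2\delta,T}(\xi)\leq n\vartheta$. By Lemma~\ref{lem:rules}(1) and \eqref{eq:rate}, for $g$ distributed as $U_h$,
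\begin{equation}\label{eq:block}
\E_g\,\Delta_{2\delta,T-h}(g^\dagger\xi g)\leq n\vartheta+hR .
\end{equation}

Now fix values of $g_1,\ldots,g_f$ in Lemma~\ref{lem:rank}. Let $\xi_1,\ldots,\xi_f$ be independent copies of $\xi$, and set $\Xi=\sum_ig_i^\dagger\xi_ig_i$. This Gaussian has covariance $a^2\Gamma$. Let $\mathcal V$ be the span of the eigenvectors of $\Gamma$ with eigenvalue at least $h^r/4$, and let $d=\dim\mathcal V$. Since $a^2h^r/4=(160\delta)^2$, we may write $\Xi=\zeta+\zeta'$ in law, where $\zeta,\zeta'$ are independent centered Gaussians and $\zeta$ has covariance $(160\delta)^2\Pi_{\mathcal V}$.

The operator norms of $\Xi$ and of its summands have fourth moments at most $\chi:=16(anf)^4$. By Jensen's inequality, the same holds for $\zeta$ and $\zeta'$. Since $nf\leq N^{2k}$, \eqref{eq:amplitude} gives
\[
f\chi/\delta^2\leq16N^{10k}\cdot320^2N^{6r^2}\cdot a^2\leq1 .
\]
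Thus the commutator terms in the next two applications of Lemma~\ref{lem:rules} are at most $1$, and parts (3) and~(2) of that lemma yield
\[
\Delta_{4\delta,T-h}(\zeta)\leq\Delta_{2\sqrt2\delta,T-h}(\Xi)+1\leq\sum_{i=1}^f\Delta_{2\delta,T-h}(g_i^\dagger\xi g_i)+2 .
\]

The hypotheses of Lemma~\ref{lem:detect} hold with $\sigma=4\delta$ and $t=T-h$, because $\sigma^2H_\sigma(t)\leq16\epsilon_1$ and $\chi\leq\sigma^2$. That lemma and \eqref{eq:rate} give $d\leq\Delta_{4\delta,T-h}(\zeta)+N^6R$. We average over $g_1,\ldots,g_f$, use \eqref{eq:block} and Lemma~\ref{lem:rank}, and divide by $nf$:
\begin{equation}\label{eq:contradiction}
\frac{9^{-r}}{16}\leq\vartheta+\frac{hR}n+\frac{N^6R+2}{nf}.
\end{equation}

Finally, $\ln n\geq j(\omega-\ln3)$ and $\ln f\geq r(\omega-\ln3)$, while $j+r\geq(1+\eta/2)k$. Therefore
\[
\ln\frac{hR}n\leq-5\eta k\omega+2k,\qquad\ln\frac{N^6R}{nf}\leq-\frac{\eta k\omega}4+12\omega+3k .
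\]
The right side of \eqref{eq:contradiction} is thus at most $4\vartheta$. Since $r\leq k$ and $\omega\geq\frac12\ln N$, this is impossible for large $N$.
\end{proof}

\section{Proof of the main results}

We now compare the estimates of Sections~3 and~4. Proposition~\ref{prop:entropy} and \eqref{eq:code} only exclude small sets that capture $U_T$ with probability close to $1$. The following lemma, based on Ruzsa's covering argument \cite[Chapter~2]{TV}, extends this to small probabilities.

\begin{lemma}\label{lem:amplify}
Let $\mathcal C\subseteq\mathrm U(D)$ be finite, and suppose that $p:=\PP(\dist(U_T,\mathcal C)\leq\epsilon)>0$. For every integer $K\geq1$, there is a set $\mathcal C'\subseteq\mathrm U(D)$ with $|\mathcal C'|\leq4|\mathcal C|^2/p$ and
\[
\PP\bigl(\dist(U_{T/K},\mathcal C')>2\epsilon\bigr)\leq\frac{32}{Kp^2}.
\]
\end{lemma}

\begin{proof}
Write $U_T=g_K\cdots g_1$, where the $g_i$ are independent copies of $U_{T/K}$. Let $\mathcal N$ be the closed $\epsilon$-neighborhood of $\mathcal C$ in $\mathrm U(D)$, and consider the martingale $m_i=\PP(U_T\in\mathcal N\mid g_1,\ldots,g_i)$. Its total variance is at most $p$, so $\E(m_{i+1}-m_i)^2\leq p/K$ for some $i<K$. Also $\PP(m_i\geq p/2)\geq p/2$. We can therefore fix a value $u_0$ of $g_i\cdots g_1$ for which $m_i\geq p/2$ and the conditional mean of $(m_{i+1}-m_i)^2$ is at most $2/K$.

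Let $\nu$ be the law of $g_K\cdots g_{i+2}$, and call $u$ good if $\nu(\mathcal Nu_0^{-1}u^{-1})\geq p/4$. This measure is the value of $m_{i+1}$ at $g_{i+1}=u$. By Chebyshev's inequality, $g_{i+1}$ is good with probability at least $1-32/(Kp^2)$.

Choose a maximal family of good elements $u_l$ for which the sets $\mathcal Nu_0^{-1}u_l^{-1}$ are disjoint. It has at most $4/p$ members. For each good $u$, the set $\mathcal Nu_0^{-1}u^{-1}$ meets one of these sets, so $u\in u_lu_0\mathcal N^{-1}\mathcal Nu_0^{-1}$ for some $l$. Take $\mathcal C'=\bigcup_lu_lu_0\mathcal C^{-1}\mathcal Cu_0^{-1}$.
\end{proof}

Set $\epsilon_0=(\epsilon_1/32)^{1/2}$. Let $N^A\leq T\leq T_N$, where $A$ is a sufficiently large absolute constant. Let $k$ be the least positive integer with $k^2\ln(N/k)\geq\ln T$, and set $\omega=\ln(N/k)$. Then $\sqrt A\leq k\leq\sqrt N$, and
\begin{equation}\label{eq:k}
(k-1)^2\omega<\ln T\leq k^2\omega,\qquad\Phi/\sqrt2\leq k\omega\leq2\Phi .
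\end{equation}
In particular $Te^{2k\omega}\leq T_Ne^{4\sqrt{N\ln4\ln N}}\leq4^N$.

\begin{proposition}\label{prop:small}
With the notation above, every $\mathcal C\subseteq\mathrm U(D)$ with $\ln|\mathcal C|\leq Te^{(1+\eta/5)k\omega}$ satisfies
\[
\PP\bigl(\dist(U_T,\mathcal C)\leq2\epsilon_0\bigr)\leq e^{-\eta k\omega/100}.
\]
\end{proposition}

\begin{proof}
Suppose not. Apply Lemma~\ref{lem:amplify} with $K=\lceil256\epsilon_1^{-1}e^{\eta k\omega/50}\rceil$, and set $T'=T/K$. Distances between unitary matrices are at most $2$, so
\[
\E\,\dist(U_{T'},\mathcal C')^2\leq16\epsilon_0^2+4\cdot\epsilon_1/8=\epsilon_1 .
\]
Let $R=e^{(1+\eta/4)k\omega}$. Since $\frac14-\frac1{50}>\frac15$, we have
\[
\ln|\mathcal C'|\leq2\ln|\mathcal C|+k\omega\leq\epsilon_1T'R/2 .
\]
With $\delta=(T'R)^{-1/2}$, \eqref{eq:code} gives $H_\delta(T')\leq\epsilon_1T'R$. But $T'\geq e^{(k-2)^2\omega}$ and $T'R\leq4^N$ by \eqref{eq:k}, so this contradicts Proposition~\ref{prop:entropy}.
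\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with~(1). Set $L=Te^{\eta k\omega/10}\leq4^N$. We apply Proposition~\ref{prop:cover} with $k+2$ in place of $k$, so that $N/k\leq\Lambda\leq10N/k$. Its hypothesis holds because
\[
\ln(N^3L)\leq6\omega+k^2\omega+\eta k\omega/10\leq(k+2)(k+1)\omega .
\]
We obtain a set $\mathcal C$ within $N^{-1/3}\leq\epsilon_0$ of every point of $B_\infty(L)$, with
\[
\ln|\mathcal C|\leq Le^{k\omega+C(k+\omega)}\leq Te^{(1+\eta/5)k\omega}.
\]
If $\mathcal L(U_T,\epsilon_0)<L$, then $\dist(U_T,\mathcal C)\leq2\epsilon_0$. By Proposition~\ref{prop:small}, this has probability at most $e^{-\eta k\omega/100}$. In view of \eqref{eq:k}, this proves the first inequality in \eqref{eq:main}. The second is \eqref{eq:compare}, and the third follows from Lemma~\ref{lem:upper}. Decreasing $c$ accounts for both exceptional events.

For $T>T_N$, write $U_T=gU_{T_N}$ with $g$ independent of $U_{T_N}$. Take the set $\mathcal C$ constructed for time $T_N$, condition on $g$, and apply Proposition~\ref{prop:small} to $g^{-1}\mathcal C$.

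We turn to~(2). Set $T_*=\min\{\sqrt q,4^N\}e^{-5\sqrt{N\ln N}}$. Given $0<T\leq T_*$, choose an integer $m\geq1$ with $T_*/2\leq mT\leq T_*$. For large $N$, part~(1) applies at time $mT$. Together with \eqref{eq:compare}, it shows that with probability at least $1/2$,
\[
d_q(\Id,U_{mT})\geq\min\bigl\{mTe^{c\sqrt{\ln(mT)\ln N}},\ \epsilon_0\sqrt q\bigr\}\geq2mTe^{c_\lambda\sqrt{N\ln N}}
\]
for a suitable $c_\lambda>0$. The matrix $U_{mT}$ is a product of $m$ copies of $U_T$, and $d_q$ is right-invariant. Hence
\[
m\,\E\,d_q(\Id,U_T)\geq\E\,d_q(\Id,U_{mT})\geq mTe^{c_\lambda\sqrt{N\ln N}},
\]
which proves~(2).
\end{proof}

\end{document}
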